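# Lang's conjecture on homotheties, up to a factor of two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lang conjectured that the ℓ-adic Galois image of an abelian variety over a number field contains all homotheties when ℓ is large. We prove, for every abelian variety, that it contains all squares of homotheties for large ℓ, and all homotheties for a set of primes of density one. We prove the full conjecture when the geometric endomorphism ring is ℤ, and when every simple factor has odd dimension or dimension at most 6. The Mumford–Tate conjecture is not assumed.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. Let $H_\ell\subset \mathrm{Aut}(T_\ell A)$ be the image of $\mathrm{Gal}_K$, and put
$$c_\ell=[\mathbb Z_\ell^\times:\mathbb Z_\ell^\times\cap H_\ell].$$
The following conjecture comes from Lang's 1965 paper on the Manin–Mumford problem [La]. We state it as in [GM].

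**Conjecture (Lang).** $c_\ell=1$ for all but finitely many $\ell$.

### Previous results

Bogomolov [Bo] proved that $c_\ell$ is finite, and Serre [Se1] that it is bounded independently of $\ell$. Wintenberger [Wi] proved the conjecture when $g\le4$ and when $A$ satisfies the Mumford–Tate conjecture. For general $A$, the best bound I know is that of Galateau and Martínez [GM, §2.4], obtained by Wintenberger's method: for large $\ell$, the index $c_\ell$ divides $\mathrm{lcm}(1,\dots,2g)$. This bound is exponential in $g$.

### New results

**Theorem A.** For every $A/K$, we have $c_\ell\le2$ for all but finitely many $\ell$.

**Theorem B.** For every $A/K$, we have $c_\ell=1$ for a set of primes of natural density one.

**Theorem C.** Lang's conjecture holds in each of the following cases.

1. $\mathrm{End}(A_{\bar K})=\mathbb Z$, with $g$ arbitrary.
2. Each simple factor of $A_{\bar K}$ has odd dimension, or has dimension at most $6$, or satisfies the Mumford–Tate conjecture. This includes every $A$ with $g\le7$.

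By Serre's independence theorem [Se2], it follows that the adelic Galois image always contains the squares of an open subgroup of $\hat{\mathbb Z}^\times$. In the cases of Theorem C it contains an open subgroup.

I do not prove the conjecture in complete generality. Outside the cases of Theorem C, it remains possible that $c_\ell=2$ for an infinite set of primes of density zero. By Corollary 8, this can happen only if the adjoint representations of the ℓ-adic monodromy groups fail to form a rational compatible system.

### Method

The strategy has a loose parallel in the work of Paladino, Ranieri and Viada on local-global divisibility [PRV]. They single out a diagonal element of the Galois image and split the image into a diagonal part and root subgroups. They then glue cohomology classes on different subgroups through that common element.

Here the analogous element is a generic Frobenius element. A similar splitting moves the obstruction to Lang's conjecture onto a torus (Lemma 1). The groups to be glued are the $H_\ell$ for *different* $\ell$. They all contain the same Frobenius element, so the local obstructions are localizations of one global Kummer class (§6). A commutator with complex conjugation then shows that the homotheties occur in the ramification of this class (Lemma 2).

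We use Serre's Frobenius tori and two ideas of Larsen and Pink: applying Chebotarev's theorem in the variable $\ell$ [LP2], and recovering short roots from weights [LP1]. The use of class field theory in §6 is in the spirit of [Kh].

## 2. Notation and quoted results

Fix $\bar{\mathbb Q}\subset\mathbb C$, with complex conjugation $\iota$. For each $\ell$ fix an embedding $\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$ and an arithmetic Frobenius element $\varphi_\ell$.

Let $\mathcal G_\ell$ be the Zariski closure of $H_\ell$ in the $\mathbb Z_\ell$-group $\mathrm{GL}(T_\ell A)$, and let $G_\ell$ be its generic fibre. Extending $K$ replaces $c_\ell$ by a multiple, so we may extend $K$ freely. By [Se1] we may thus assume that all $G_\ell$ are connected and that all endomorphisms of $A$ are defined over $K$.

We use the following results.

**(F1)** (Faltings [Fa].) $G_\ell$ is reductive, and its commutant on $V_\ell A$ is $\mathrm{End}(A)\otimes\mathbb Q_\ell$.

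**(F2)** (Serre, Wintenberger [Wi]; see [Zy, Theorem 1.2].) For large $\ell$, the group scheme $\mathcal G_\ell$ is reductive, and $[\mathcal G_\ell(\mathbb Z_\ell):H_\ell]$ is bounded independently of $\ell$.

**(F3)** (Pink [Pi, Corollary 5.11].) Over $\bar{\mathbb Q}_\ell$, the simple factors of $G_\ell$ have type $A$, $B$, $C$ or $D$. Each irreducible constituent of $V_\ell A\otimes\bar{\mathbb Q}_\ell$ restricts to a tensor product of minuscule or trivial representations of these factors.

**(F4)** (Serre; see [LP3] and [Zy, §2.5].) The rank $r$ of $G_\ell$ is independent of $\ell$. For a set of places $v$ of density one, the Frobenius eigenvalues at $v$ generate a free abelian subgroup of $\bar{\mathbb Q}^\times$ of rank $r$.

By (F2) we can fix an even integer $N\ge4$ and a finite set $S$ of primes such that, for $\ell\notin S$,
$$\mathcal G_\ell\text{ is reductive and }H_\ell\text{ contains all }N\text{-th powers in }\mathcal G_\ell(\mathbb Z_\ell).\tag{1}$$
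We include in $S$ the primes that divide $N$ or ramify in $K$. Fix a primitive $N$-th root of unity $\zeta$.

### Frobenius tori

Call a place $v$ of $K$ *good* if it has degree one, its residue characteristic $p$ is not in $S$, $A$ has good reduction at $v$, and $v$ has the property in (F4). Good places have density one. The letter $p$ always denotes the residue characteristic of $v$.

For good $v$, let $T_v$ be the $\mathbb Q$-torus whose character group $X_v$ is the Galois module generated by the Frobenius eigenvalues. We write $X_v$ additively and denote its dual by $Y_v$. The inclusion of $X_v$ in $\bar{\mathbb Q}^\times$ is a point $t_v\in T_v(\mathbb Q)$, and we write it as $x\mapsto x(t_v)$. Let $\Omega_v\subset X_v$ correspond to the set of eigenvalues.

For $\ell\ne p$, choose a Frobenius element $F_{v,\ell}\in H_\ell$. It is semisimple, and $t_v\mapsto F_{v,\ell}$ identifies $T_v\otimes\mathbb Q_\ell$ with the Zariski closure of its powers. By (F4) this is a maximal torus of $G_\ell$. Let $R_{v,\ell}\subset X_v$ be the corresponding root system.

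By Weil's theorem there is $w\in Y_v$ with
$$|x(t_v)|^2=p^{\langle x,w\rangle}\qquad(x\in X_v).$$
It is the cocharacter of homotheties and is defined over $\mathbb Q$. Let $m$ be the multiplier character of the Weil pairing, so that $m(t_v)=p$. We use the letters $w,m$ on any maximal torus of $G_\ell$.

The numbers $x(t_v)$ are units away from $p$, and $X_v$ is torsion-free. Kronecker's theorem therefore gives:
$$\text{if }\langle x,w\rangle=0\text{ and }x(t_v)\text{ is a unit at all places above }p,\text{ then }x=0.\tag{2}$$

Finally, let $\ell\nmid N$ and let $\zeta'$ be a primitive $N$-th root of unity. There is a generator $b$ of $\mu_{N(\ell-1)}$ with $b^{\ell-1}=\zeta'$. Thus
$$\varphi_\ell(b)=\zeta' b,\qquad a:=b^N\text{ generates }\mu_{\ell-1}\subset\mathbb Z_\ell^\times.\tag{3}$$

## 3. Two lemmas

For $\ell\notin S$ choose a maximal torus $\mathcal T_\ell$ of $\mathcal G_\ell$ over $\mathbb Z_\ell$. Let $Y_\ell$ be its geometric cocharacter lattice and $Q^\vee\subset Y_\ell$ the coroot lattice. By the isogeny theorem for reductive group schemes, a Galois-stable lattice $Y'$ with
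$$Q^\vee+NY_\ell\subset Y'\subset Y_\ell\tag{4}$$
defines a central isogeny $\mathcal G'\to\mathcal G_\ell$ over $\mathbb Z_\ell$, where $\mathcal G'$ has cocharacter lattice $Y'$. The kernel is killed by $N$, so the isogeny is finite étale.

**Lemma 1.** For $\ell\notin S$, the group $H_\ell$ is normal in $\mathcal G_\ell(\mathbb Z_\ell)$. There is a surjective homomorphism $\rho_\ell:Y_\ell\to D_\ell:=\mathcal G_\ell(\mathbb Z_\ell)/H_\ell$ with the following properties.

- (a) It kills $Q^\vee+NY_\ell$.
- (b) The image of $\mathbb Z_\ell^\times$ in $D_\ell$ is generated by $\rho_\ell(w)$. Hence $c_\ell$ is the order of $\rho_\ell(w)$. It divides $\ell-1$.
- (c) For $Y'$ as in (4), the image of $\mathcal G'(\mathbb Z_\ell)$ in $D_\ell$ is $\rho_\ell(Y')$.
- (d) Some $y\in\ker\rho_\ell$ has $\langle m,y\rangle$ prime to $\ell-1$.

*Proof.* Let $G,T$ be the special fibres of $\mathcal G_\ell,\mathcal T_\ell$. Reduction $\mathcal G_\ell(\mathbb Z_\ell)\to G(\mathbb F_\ell)$ is onto and has pro-$\ell$ kernel. By (1), $H_\ell$ is the full preimage of its image $\bar H$.

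Let $G^{sc}$ be the simply connected cover of the derived group, and let $G^+$ be the image of $G^{sc}(\mathbb F_\ell)$ in $G(\mathbb F_\ell)$. By Steinberg's theorem, $G^+$ is generated by unipotent elements. These are $N$-th powers, so $G^+\subset\bar H$.

The surjection $G^{sc}\rtimes T\to G$ has a torus as kernel. Lang's theorem on connected groups over finite fields gives
$$G(\mathbb F_\ell)=T(\mathbb F_\ell)\,G^+.$$
So $G(\mathbb F_\ell)/G^+$ is abelian, $H_\ell$ is normal, and $T(\mathbb F_\ell)\to D_\ell$ is onto.

Choose a finite field $k$ splitting $T$ and a generator $\eta$ of $k^\times$. For any $\mathbb F_\ell$-torus split by $k$, the map $y\mapsto \mathrm{Norm}_{k/\mathbb F_\ell}\,y(\eta)$ is a functorial surjection from its cocharacter lattice onto its $\mathbb F_\ell$-points. Applied to $T$, it defines $\rho_\ell$.

Functoriality for the maximal torus of $G^{sc}$, together with (1), gives (a). Functoriality for $w:\mathbb G_m\to T$ gives (b). For (c), apply the displayed decomposition to the special fibre of $\mathcal G'$ and use functoriality again.

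Since $\ell$ is unramified in $K$, the cyclotomic character gives $m(\bar H)=\mathbb F_\ell^\times$. Since $m$ kills $G^+$, also $m(\bar H\cap T(\mathbb F_\ell))=\mathbb F_\ell^\times$. This gives (d). ∎

**Lemma 2.** Let $v$ be good. There is $\gamma\in\mathrm{Gal}_{\mathbb Q}$, a product of two elements of inertia groups above $p$, such that
$$\gamma(u)=w(\zeta)\,u\qquad\text{for every }u\in T_v(\bar{\mathbb Q})\text{ with }u^N=t_v.$$

*Proof.* Let $q=p^{1/N}>0$. The polynomial $X^N-p$ is Eisenstein over $\mathbb Q_p^{nr}$. So some $\tau$ in an inertia group above $p$ satisfies $\tau q=\zeta q$, and it fixes $\zeta$. Put $\gamma=(\iota\tau^{-1}\iota)\tau$.

Suppose $z^N=x(t_v)$ with $x\in X_v$, and put $k=\langle x,w\rangle$. Every conjugate $z'$ of $z$ satisfies $\iota z'=q^k/z'$. Hence
$$\gamma z=\iota\tau^{-1}\!\left(\frac{q^k}{\tau z}\right)=\iota\!\left(\frac{\zeta^{-k}q^k}{z}\right)=\zeta^k z .$$
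Taking $N$-th powers shows that $\gamma$ acts trivially on $X_v$. Now take $z=x(u)$. ∎

## 4. Proof of Theorem B

For good $v$, let $L_v$ be the field generated by all $N$-th roots of the Frobenius eigenvalues. It is Galois over $\mathbb Q$, of degree at most $d=(2g)!\,N^{2g+1}$. Every $N$-th root of $t_v$ in $T_v$ is defined over $L_v$.

Let $C_v\subset\mathrm{Gal}(L_v/\mathbb Q)$ be the set of $\phi$ such that $\phi(u)=w(\zeta')u$ for some $N$-th root $u$ of $t_v$ and some primitive $N$-th root of unity $\zeta'$. This set is stable under conjugation.

**Lemma 3.** For fixed $v$, all but finitely many primes $\ell$ with $\varphi_\ell\in C_v$ have $c_\ell=1$.

*Proof.* Exclude $S\cup\{p\}$, the primes ramified in $L_v$, and the primes dividing the discriminant of the minimal polynomial of Frobenius. Write $F=F_{v,\ell}$.

Take $u,\zeta'$ with $\varphi_\ell(u)=w(\zeta')u$, and take $a,b$ as in (3). The point $s=u\,w(b)^{-1}$ is unramified at $\ell$ and fixed by $\varphi_\ell$. So $s\in T_v(\mathbb Q_\ell)\subset\mathbb Q_\ell[F]$, and $s^N=a^{-1}F$.

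The eigenvalues of $s$ are units, and $\mathbb Z_\ell[F]$ is the maximal order of $\mathbb Q_\ell[F]$. Hence $s\in\mathcal G_\ell(\mathbb Z_\ell)$. By (1), $H_\ell$ contains $a=Fs^{-N}$ and $1+\ell\mathbb Z_\ell$. ∎

**Lemma 4.** For every finite Galois extension $L/\mathbb Q$ there is a good $v$ with the following property: each $\sigma\in\mathrm{Gal}(L/\mathbb Q)$ has an extension to $LL_v$ whose restriction to $L_v$ lies in $C_v$.

*Proof.* For each $\sigma$, choose a prime $\ell_\sigma\notin S$ and a lift $\phi_\sigma\in\mathrm{Gal}_{\mathbb Q}$ lying in a decomposition group above $\ell_\sigma$. Choose a good $v$ that splits completely in all the fields $K(A[\ell_\sigma])$, with $p$ unramified in $L$ and different from all $\ell_\sigma$.

Then $F_{v,\ell_\sigma}\equiv1\pmod{\ell_\sigma}$. This element topologically generates a pro-$\ell_\sigma$ subgroup of $T_v(\mathbb Q_{\ell_\sigma})$, in which it has an $N$-th root. Hence $\phi_\sigma$ fixes an $N$-th root $u_\sigma$ of $t_v$.

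The element $\gamma$ of Lemma 2 is trivial on $L$. So $\gamma\phi_\sigma$ extends $\sigma$ and sends $u_\sigma$ to $w(\zeta)u_\sigma$. ∎

Suppose that all but finitely many primes with $c_\ell>1$ have their Frobenius in a conjugation-stable subset $B\subset\mathrm{Gal}(L/\mathbb Q)$ of proportion $\beta$. Take $v$ as in Lemma 4. From the preimage of $B$ in $\mathrm{Gal}(LL_v/\mathbb Q)$, delete the elements that restrict into $C_v$.

By Lemma 3 the remaining set has the same property as $B$. Each fibre over $B$ has at most $d$ elements and has lost at least one. So the new proportion is at most $(1-1/d)\beta$.

Starting from $L=\mathbb Q$ and iterating, Chebotarev's theorem bounds the upper density of $\{\ell:c_\ell>1\}$ by $(1-1/d)^k$ for every $k$. This proves Theorem B. ∎

## 5. The short roots are independent of ℓ

Let $Z$ be the centre of $\mathrm{End}(A)\otimes\mathbb Q$. By (F1), the isomorphism classes of irreducible constituents of $V_\ell A\otimes\bar{\mathbb Q}_\ell$ are indexed by the algebra homomorphisms $\sigma:Z\to\bar{\mathbb Q}$. Write $U_\sigma$ for these constituents, and $\Omega_\sigma\subset\Omega_v$ for the set of weights of $U_\sigma$.

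Let $\pi$ be the Frobenius endomorphism of the reduction $A_v$. The algebra $Z[\pi]\otimes\mathbb Q_\ell$ acts faithfully on $V_\ell A$. So the eigenvalues of Frobenius on $U_\sigma$ are the images of $\pi$ under the extensions of $\sigma$ to $Z[\pi]$. Thus the sets $\Omega_\sigma$ do not depend on $\ell$, and $\mathrm{Gal}_{\mathbb Q}$ permutes them.

Call a root *short* if it has minimal length in its irreducible component. Let $R^s$ be the system of short roots and $Q^\vee_s$ the lattice spanned by their coroots.

**Lemma 5.** The set $R^s_{v,\ell}\subset X_v$ and the lattice $Q_s^\vee\subset Y_v$ are Galois-stable and independent of $\ell\neq p$. Moreover $2Q^\vee\subset Q_s^\vee\subset Q^\vee$.

*Proof.* We show that the short roots are exactly the edge vectors of the polytopes $\mathrm{conv}(\Omega_\sigma)$. By (F3), each such polytope is a translate of a product of minuscule weight polytopes of simple factors. Every simple factor occurs for some $\sigma$. So it suffices to treat one simple factor.

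- *Types $A$ and $D$.* The weights on a face form one orbit of a subgroup generated by reflections. So the ends of an edge are exchanged by a reflection. They differ by a root, since the weights are minuscule. The Weyl group is transitive on roots, so every root occurs.
- *Type $B_n$, $n\ge2$.* The polytope is the cube with vertices $(\pm\frac12,\dots,\pm\frac12)$. Its edge vectors are the short roots $\pm e_i$.
- *Type $C_n$, $n\ge3$.* The vertices are $\pm e_i$. The edge vectors are the short roots $\pm e_i\pm e_j$.

This proves the assertion about $R^s$.

The form $\sum_{\omega\in\Omega_v}\langle\omega,y\rangle^2$ on $Y_v$ is positive definite. It is invariant under $\mathrm{Gal}_{\mathbb Q}$ and under the Weyl group of every $G_\ell$. Coroots are obtained from roots by means of this form, which proves the assertion about $Q_s^\vee$.

For $B_n$ we have $Q_s^\vee=2\mathbb Z^n\subset Q^\vee\subset\mathbb Z^n$. For $C_n$, the lattice $Q_s^\vee$ has index $2$ in $Q^\vee$. This gives the inclusions. ∎

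## 6. Gluing the primes, and the proof of Theorem A

From now on, densities are Dirichlet densities.

### 6.1. A counting lemma

Let $E/\mathbb Q$ be a finite Galois extension that contains $\mu_N$ and is unramified outside $S$. Let $E_1$ be its Hilbert class field. Let $M$ be a finite $\mathrm{Gal}(E/\mathbb Q)$-module killed by $N$.

For $\ell\notin S$ we identify $H^1_{ur}(\mathbb Q_\ell,M)$ with $M/(\varphi_\ell-1)M$. For a submodule $M'$, let $M'\langle\ell\rangle$ be its image in this quotient. If $\xi\in H^1(\mathbb Q,M)$ is unramified at $\ell$, write $\xi(\ell)\in M\langle\ell\rangle$ for its localization.

Suppose $\xi$ is unramified outside $S\cup\{p\}$, with $p\notin S$. Its restriction to $\mathrm{Gal}_E$ is a homomorphism. Let $M(\xi)$ be the submodule generated by the images of the inertia groups above $p$.

**Lemma 6.** There is a constant $C=C(E,M,N,S)$ with the following property. Let $M'\subset M$ be a submodule, let $\ell_1,\dots,\ell_k\notin S$ be distinct primes, and let $x_i\in M\langle\ell_i\rangle$. Consider the primes $p\notin S\cup\{\ell_1,\dots,\ell_k\}$ that split completely in $E_1$ and admit a class $\xi$, unramified outside $S\cup\{p\}$, with
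$$M(\xi)=M',\qquad \xi(\ell_i)=x_i\quad(1\le i\le k).$$
These primes have upper density at most $C/\prod_i|M'\langle\ell_i\rangle|$.

*Proof.* Let $P=\mathrm{Res}_{E/\mathbb Q}\mathbb G_m$, with Kummer map $\delta:E^\times\to H^1(\mathbb Q,P[N])$. The module $P[N]$ is induced from the $\mathrm{Gal}_E$-module $\mu_N$. So each homomorphism $\nu:\mu_N\to M$ extends to a Galois map $f_\nu:P[N]\to M$, whose image is the submodule generated by $\nu(\mu_N)$.

Take $p$ and $\xi$ as in the statement, and fix a place of $\bar{\mathbb Q}$ above $p$. On its inertia group, $\xi$ is the composite of the tame character $\tau\mapsto\tau(p^{1/N})/p^{1/N}$ with some $\nu:\mu_N\to M$. The image of $f_\nu$ is $M'$.

The prime of $E$ below our place is principal, say $(\varpi)$. As $p$ splits completely, $\varpi$ has valuation one at this place and its other conjugates are units there. So $\xi$ and $f_\nu\delta(\varpi)$ agree on the inertia group. Therefore
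$$\xi=f_\nu\delta(\varpi)+\xi_0,$$
where $\xi_0$ lies in the finite group $\Xi$ of classes unramified outside $S$.

Fix $\nu$ and $\xi_0$. Localizing $f_\nu\delta$ gives a homomorphism
$$\Phi:(\mathcal O_E/\ell_1\cdots\ell_k)^\times=\prod_iP(\mathbb F_{\ell_i})\longrightarrow\prod_iM'\langle\ell_i\rangle .$$
It is onto, because $P(\mathbb F_\ell)\to H^1(\mathbb F_\ell,P[N])$ is onto by Lang's theorem. The conditions $\xi(\ell_i)=x_i$ prescribe $\Phi(\varpi)$.

Prime ideals are equidistributed in ray classes. So the principal primes having a generator with a prescribed value of $\Phi$ have density at most
$$|\Phi(\mathcal O_E^\times)|\Big/\prod_i|M'\langle\ell_i\rangle|.$$
The same bound holds for the upper density of the completely split rational primes below them. Summing over $\nu$ and $\xi_0$, we may take $C=|M|\,|\Xi|\,[\mathcal O_E^\times:(\mathcal O_E^\times)^N]$. ∎

### 6.2. Systems of covers

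A *system of covers* consists of

- a Galois-stable lattice $Y'_\ell$ satisfying (4), for each $\ell\notin S$;
- a Galois-stable lattice $Y'_v\subset Y_v$, for each $v$ in a set of good places of density one.

For $\ell\notin S\cup\{p\}$, we require that $Y'_v$ correspond to $Y'_\ell$ when $T_v$ is conjugated to $\mathcal T_\ell$ in $G_\ell(\bar{\mathbb Q}_\ell)$. The choice of conjugation does not matter, since the Weyl group acts trivially on $Y_\ell/Q^\vee$.

Fix such a system, and consider only places $v$ in its density-one set. Let $\mathcal G'_\ell\to\mathcal G_\ell$ and $T'_v\to T_v$ be the associated isogenies, with kernels $M_\ell$ and $M_v$. The first is finite étale over $\mathbb Z_\ell$. So it has a connecting homomorphism
$$\kappa_\ell:\mathcal G_\ell(\mathbb Z_\ell)\to H^1_{ur}(\mathbb Q_\ell,M_\ell),$$
whose kernel is the image of $\mathcal G'_\ell(\mathbb Z_\ell)$. The connecting homomorphism of the second sends $t_v$ to a global class $\xi_v\in H^1(\mathbb Q,M_v)$.

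Over $\mathbb Q_\ell$, the second isogeny is the pullback of the first. So for $\ell\notin S\cup\{p\}$,
$$M_v|_{\mathrm{Gal}_{\mathbb Q_\ell}}\cong M_\ell,\qquad \xi_v\text{ is unramified at }\ell,\qquad\xi_v(\ell)=\kappa_\ell(F_{v,\ell}).\tag{5}$$
The isomorphism in (5) may depend on $v$.

By (5), the splitting fields of any two modules $M_v$ have the same completely split primes, with finitely many exceptions. Hence these fields are all equal. Let $E$ be this field with $\mu_N$ adjoined, and enlarge $S$ to contain the primes ramified in $E$. Since $|M_v|\le N^r$, the $M_v$ fall into finitely many isomorphism classes.

The $N$-th power map of $T_v$ factors as $T_v\to T'_v\to T_v$. This gives a map $T_v[N]\to M_v$, which sends the Kummer cocycle $\tau\mapsto\tau(u)/u$ of $t_v$ to a cocycle representing $\xi_v$. Let $z_v\in M_v$ be the image of $w(\zeta)$. Lemma 2 shows that
$$z_v\in M(\xi_v).\tag{6}$$
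Take $a,b$ as in (3) with $\zeta'=\zeta$. Computing with the $N$-th root $w(b)$ of $w(a)$ shows that, under (5),
$$\kappa_\ell(a)\text{ is the class of }z_v\text{ in }M_v\langle\ell\rangle.\tag{7}$$

**Proposition 7.** For any system of covers, $\rho_\ell(w)\in\rho_\ell(Y'_\ell)$ for all but finitely many $\ell$.

*Proof.* Let $E_2$ be the maximal abelian extension of $E$ of exponent dividing $N$ that is unramified outside $S$. It is finite and Galois over $\mathbb Q$. Choose a finite set $S_1$ of primes outside $S$ whose Frobenius classes cover $\mathrm{Gal}(E_2/\mathbb Q)$.

Let $\mathcal V$ be the set of $v$ with $p\notin S_1$ that split completely in $KE_1$ and in $K(A[\ell])$ for all $\ell\in S_1$. Their residue characteristics split completely in $E_1$ and have lower density $\beta>0$.

We first claim that, for $v\in\mathcal V$,
$$\xi_v(\ell)\in M(\xi_v)\langle\ell\rangle\qquad\text{for all }\ell\notin S\cup\{p\}.\tag{8}$$
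The image $\bar\xi$ of $\xi_v$ in $H^1(\mathbb Q,M_v/M(\xi_v))$ is unramified outside $S$. So it is inflated from $\mathrm{Gal}(E_2/\mathbb Q)$, and whether $\bar\xi(\ell)$ vanishes depends only on the Frobenius class of $\ell$ in that group.

For $\ell\in S_1$, the element $F_{v,\ell}\equiv 1 \pmod\ell$ is an $N$-th power in $\mathcal G_\ell(\mathbb Z_\ell)$. So $\xi_v(\ell)=0$ by (5). Hence $\bar\xi(\ell)=0$ for all $\ell\notin S$, which proves (8).

Now suppose the proposition fails at distinct primes $\ell_1,\dots,\ell_k\notin S$. At each of them, Lemma 1(b),(c) gives $a\notin H_\ell\cdot\ker\kappa_\ell$, that is, $\kappa_\ell(a)\notin\kappa_\ell(H_\ell)$.

Let $v\in\mathcal V$ with $p\ne\ell_1,\dots,\ell_k$, and put $M'=M(\xi_v)$. By (5)–(8), both $\xi_v(\ell_i)$ and the class of $z_v$ lie in $M'\langle\ell_i\rangle$, and they are different. For a fixed isomorphism class of the triple $(M_v,M',z_v)$, the number of possible vectors $(\xi_v(\ell_i))_i$ is therefore at most
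$$\prod_i\big(|M'\langle\ell_i\rangle|-1\big)\le(1-N^{-r})^k\prod_i|M'\langle\ell_i\rangle|.$$
Apply Lemma 6 to each vector, and sum over the vectors and the finitely many triples. We obtain
$$\beta\le C'(1-N^{-r})^k,$$
with $C'$ independent of $k$ and of the $\ell_i$. So $k$ is bounded. ∎

**Proof of Theorem A.** For $Y=Y_\ell$ or $Y_v$, put
$$Y'=NY+\big(Y\cap\tfrac12Q_s^\vee\big).$$
By Lemma 5 this is a system of covers, and $2Y'_\ell\subset NY_\ell+Q^\vee$. Proposition 7 and Lemma 1(a) give $2\rho_\ell(w)=0$ for large $\ell$. So $c_\ell\le2$ by Lemma 1(b). ∎

Say that $A$ has *rational roots* if, for a set of good $v$ of density one, $R_{v,\ell}$ is Galois-stable and independent of $\ell\ne p$. The numbers $\alpha(t_v)$, for $\alpha\in R_{v,\ell}$, are the eigenvalues other than $1$ of $F_{v,\ell}$ on $\mathrm{Lie}\,G_\ell$. So $A$ has rational roots if these adjoint representations form a rational compatible system.

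**Corollary 8.** If $A$ has rational roots, then Lang's conjecture holds for $A$.

*Proof.* As in Lemma 5, the coroot lattice in $Y_v$ is then Galois-stable and independent of $\ell$. Apply Proposition 7 and Lemma 1 to $Y'=NY+Q^\vee$. ∎

## 7. Proof of Theorem C(2)

We show that $A$ has rational roots. Let $A_j$ be the simple factors of $A$. Then $\mathrm{Lie}\,G_\ell(A)$ embeds in $\bigoplus_j\mathrm{Lie}\,G_\ell(A_j)$ and surjects onto each summand. Its set of Frobenius eigenvalues is the union of the sets for the $A_j$. So we may assume that $A$ is simple.

Kisin and Zhou [KZ] prove that, at a place of good reduction with $p>2$, the geometric conjugacy class of Frobenius in the Mumford–Tate group is defined over $\mathbb Q$ and independent of $\ell\ne p$. If $A$ satisfies the Mumford–Tate conjecture, this gives rational roots.

Assume now that $g$ is odd or $g\le6$. Put $h=\dim U_\sigma$. Then $2g=he[Z:\mathbb Q]$, where $e^2=\dim_Z(\mathrm{End}(A)\otimes\mathbb Q)$. By Lemma 5, only the long roots need attention. They come from factors of type $B_n$ with $n\ge2$ or $C_n$ with $n\ge3$. The minuscule representations of these factors have dimension $2^n$ and $2n$ respectively.

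**Case 1: $Z$ is totally real.** Each $U_\sigma$ carries a nondegenerate form with multiplier $m$. For all $\ell$, this form is alternating in Albert types I and II and symmetric in type III [Mi, §2]. The nontrivial tensor factors of $U_\sigma$ are therefore self-dual. Their weights come in pairs $\pm x$, so they have even dimension.

We claim that if a factor with long roots acts nontrivially on $U_\sigma$, then the derived group acts on $U_\sigma$ as $\mathrm{Sp}_h$.

If $4\nmid h$ or $h=4$, there is only one nontrivial tensor factor, and the claim follows (note that $B_2=C_2$). Otherwise $h=2g\in\{8,12\}$ and $U_\sigma$ is symplectic. The possibilities other than $C_{h/2}$ are $B_3$, $B_2\times A_1$ and $C_3\times A_1$. These all give orthogonal representations, which proves the claim.

In particular, there are no long roots in type III.

In types I and II, the derived group acts as $\mathrm{Sp}_h$ exactly when $\dim\mathrm{conv}(\Omega_\sigma)=h/2$. Indeed, by Borel–de Siebenthal, an irreducible connected subgroup of maximal rank in $\mathrm{Sp}_h$ is the whole group. Hence
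$$R_{v,\ell}=R^s\cup\{2\omega-m:\ \omega\in\Omega_\sigma,\ \dim\mathrm{conv}(\Omega_\sigma)=h/2\}.$$
This set is Galois-stable and independent of $\ell$.

**Case 2: $Z$ is a CM field.** We show that there are no long roots. Here $h$ divides $g$. If there are long roots, then $h$ is even and $h\ge4$. So $h=g\in\{4,6\}$, the field $Z$ is imaginary quadratic, and the derived group acts on some $U_\sigma$ as $\mathrm{Sp}_h$.

Let $\chi\in X_v$ be the multiplier of this symplectic form. The weights in $\Omega_\sigma$ fall into pairs with sum $\chi$, so $\frac h2\chi=\sum_{\omega\in\Omega_\sigma}\omega$. Thus $\chi$ is fixed by $\mathrm{Gal}_{\sigma(Z)}$, and $\chi(t_v)$ is an integer of $\sigma(Z)$ of norm $p^2$. It generates either the ideal $(p)$ or the square of a split prime $\mathfrak p$.

Normalize valuations so that $p$ has valuation $1$. All Frobenius eigenvalues then have valuations in $[0,1]$. If $\chi(t_v)$ generates $\mathfrak p^2$, every eigenvalue on $U_\sigma$ has valuation $1$ above $\mathfrak p$ and $0$ above $\bar{\mathfrak p}$. By (2), all weights of $U_\sigma$ coincide, which is absurd.

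So $\chi(t_v)$ generates $(p)$, and (2) gives $\chi=m$. Then $\Omega_\sigma=m-\Omega_\sigma=\Omega_{\bar\sigma}$. This forces $U_\sigma\cong U_{\bar\sigma}$, contrary to (F1).

In both cases $A$ has rational roots, and Corollary 8 applies. ∎

## 8. Proof of Theorem C(1)

Assume $\mathrm{End}(A)=\mathbb Z$. Then $V_\ell A$ is absolutely irreducible, its weights have multiplicity one, and the centre of $G_\ell$ is $\mathbb G_m$.

Let $I$ be the set of irreducible components of $R^s\subset X_v$. By the description in Lemma 5, $\Omega_v$ is a direct product:
$$\Omega_v=\tfrac m2+\sum_{i\in I}\Omega_i,$$
where $\Omega_i$ is the projection of $\Omega_v$ to the span of the component $i$. The Galois group permutes the $\Omega_i$. The difference of two elements of $\Omega_i$ lies in $X_v$.

Let $a_v\in\mathbb Z$ be the trace of Frobenius. Since $G_\ell$ is connected, the trace-zero locus has measure zero in $H_\ell$. By Chebotarev's theorem, $a_v\ne0$ for a set of $v$ of density one. We keep only these $v$, and also require $p>4g^2$. Then $|a_v|\le2g\sqrt p<p$, so $p\nmid a_v$.

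### Step 1: the Galois group is transitive on $I$

Put
$$s_i=\sum_{x,x'\in\Omega_i}(x-x')(t_v).$$
Then $\tau(s_i)=s_{\tau i}$ for $\tau\in\mathrm{Gal}_{\mathbb Q}$, and $\prod_is_i=a_v^2/p$.

Let $\mathrm{val}$ be a valuation of $\bar{\mathbb Q}$ with $\mathrm{val}(p)=1$. Put $d_i=\max_{x,x'\in\Omega_i}\mathrm{val}\big((x-x')(t_v)\big)$. The Frobenius eigenvalues have valuations in $[0,1]$, so
$$d_i\ge0,\qquad\sum_id_i\le1,\qquad \mathrm{val}(s_i)\ge-d_i,\qquad\sum_i\mathrm{val}(s_i)=-1.\tag{9}$$

For each Galois orbit $J\subset I$, the product $\prod_{i\in J}s_i$ is rational. For some $J$ it has valuation at most $-1$. By (9), $d_i=0$ for $i\notin J$, and this holds for every choice of $\mathrm{val}$. By (2), such an $\Omega_i$ would be a single point, which is impossible. So $J=I$.

If no $G_\ell$ has long roots, Lemma 5 and Corollary 8 finish the proof. Otherwise, transitivity and Lemma 5 leave two cases.

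- **(B)** Every component of $R^s$ has type $A_1$.
- **(C)** For some $n\ge3$, every $\Omega_i$ has the form $\{\pm e_{i1},\dots,\pm e_{in}\}$ with the $e_{ij}$ linearly independent.

### Step 2: case (B)

For every $\ell$, all simple factors of $G_\ell$ have type $A_1$ or $B_n$. So the Weyl group contains the map $y\mapsto\langle m,y\rangle w-y$. Hence
$$2y\equiv\langle m,y\rangle w\pmod{Q^\vee}\qquad(y\in Y_\ell).$$
Taking $y$ as in Lemma 1(d), we see that $c_\ell$ divides an integer prime to $\ell-1$. It also divides $\ell-1$. So $c_\ell=1$ for $\ell\notin S$.

### Step 3: a system of covers in case (C)

For every $\ell$, the space $V_\ell A\otimes\bar{\mathbb Q}_\ell$ is a tensor product of standard representations of groups $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n}$, one for each $i$. The product is symplectic, so at least one factor $i_0$ is symplectic. The index $i_0$ may depend on $\ell$.

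Define a rational cocharacter $\mu$ by
$$\langle m,\mu\rangle=1,\qquad\langle e_{i_0j},\mu\rangle=\tfrac12,\qquad\langle e_{ij},\mu\rangle=0\quad(i\ne i_0).$$
It pairs integrally with all weights, so $\mu\in Y_\ell$. Also $2\mu-w$ is the sum of the coroots of the long roots $2e_{i_0j}$. Thus
$$w\in2Y_\ell+Q^\vee.\tag{10}$$

For $Y=Y_\ell$ or $Y_v$, let $Y'$ be the lattice dual to the lattice with basis $m/2$ and the $e_{ij}$. In these coordinates, $Y'=\mathbb Zw\oplus\bigoplus_i\mathbb Z^n$.

Since $m$ and the $2e_{ij}$ are characters, $2Y\subset Y'\subset Y$. The coroot lattices of $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n}$ both lie between $2\mathbb Z^n$ and $\mathbb Z^n$. So the $Y'$ form a system of covers, and
$$2Y'_\ell\subset2\mathbb Zw+Q^\vee.\tag{11}$$
The kernel $M_v$ is the permutation module $\{\pm1\}^I$: every $x\in\Omega_i$ takes the value $\varepsilon_i$ at the point $(\varepsilon_i)_i$. We use the notation of §6.2 for this system.

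### Step 4: $M(\xi_v)=M_v$ when $p$ splits completely in $E$

Let $t'\in T'_v(\bar{\mathbb Q})$ lift $t_v$. Since $\Omega_i=-\Omega_i$, the sum $\sum_{x\in\Omega_i}x(t')$ is a square root of $s_i\in E^\times$. So the restriction of $\xi_v$ to $\mathrm{Gal}_E$ is
$$\tau\longmapsto\big(\tau\sqrt{s_i}/\sqrt{s_i}\big)_{i\in I}.$$
The numbers $\mathrm{val}(s_i)$ are integers. By (9), exactly one equals $-1$ and the others are $0$. So an inertia group above $p$ maps onto one coordinate subgroup of $\{\pm1\}^I$. By Step 1, $M(\xi_v)=M_v$.

### Step 5: $\kappa_\ell$ is surjective on $H_\ell$ for large $\ell$

Put $n_\ell=|H^1_{ur}(\mathbb Q_\ell,M_\ell)|$. Suppose surjectivity fails at distinct primes $\ell_1,\dots,\ell_k\notin S$. Then $|\kappa_{\ell_j}(H_{\ell_j})|\le n_{\ell_j}/2$.

Consider the $v$ that split completely in $KE_1$ and satisfy $\kappa_{\ell_j}(F_{v,\ell_j})=0$ for all $j$. By Chebotarev's theorem, their residue characteristics have lower density at least
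$$\frac{1}{[KE_1:\mathbb Q]}\prod_j\frac{2}{n_{\ell_j}}.$$
By (5), Step 4 and Lemma 6 with all $x_j=0$, they have upper density at most $C''/\prod_jn_{\ell_j}$. Here $C''$ is independent of $k$ and of the $\ell_j$. So $2^k\le C''[KE_1:\mathbb Q]$, and $k$ is bounded.

### Conclusion

For large $\ell$, Step 5 gives $\mathcal G_\ell(\mathbb Z_\ell)=H_\ell\cdot\ker\kappa_\ell$. So $D_\ell=\rho_\ell(Y'_\ell)$ by Lemma 1(c). By (11) and Theorem A, $2D_\ell=0$. By (10), $\rho_\ell(w)\in2D_\ell$. Hence $c_\ell=1$. ∎
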